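\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cJ}{\mathcal{J}}

\title{Exact Directed Hopsets in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An exact hopset with hopbound $\beta$ is a set of weighted edges whose addition to a graph changes no distance and gives every connected pair a shortest path of at most $\beta$ edges. Random sampling yields an exact hopset of linear size with $\beta=\tilde O(\sqrt n)$. That hopbound is optimal, but the construction takes $\tilde O(m\sqrt n)$ time. The known algorithms with nearly linear running time preserve distances only up to a factor $1+\epsilon$.

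We remove the approximation. For directed graphs with polynomially bounded nonnegative integer weights, we construct an exact hopset with at most $n$ edges and $\beta=n^{1/2+o(1)}$ in $m^{1+o(1)}$ time. More generally, we obtain $p$ edges and $\beta=n^{1+o(1)}/\sqrt p$ for every $p$, in almost linear time whenever $p\le\sqrt{mn}$. This matches the Bodwin--Hoppenworth lower bound up to $n^{o(1)}$. The algorithm also runs in parallel with the same work and span $n^{1/2+o(1)}$. The main technical contribution is a way to assign a few potential functions to each part of the graph so that every shortest path becomes much shorter, under one of them, in almost all of the parts it visits.
\end{abstract}

\section{Introduction}

Parallel, distributed and dynamic shortest-path algorithms tend to be fast when shortest paths have few edges. A standard preprocessing step is therefore to add edges that skip over long stretches of the graph. The added edges should be few, they should be quick to find, and they should distort distances as little as possible. For a directed graph with $n$ vertices and $m$ edges, the quick constructions have so far all introduced distortion. This paper shows that distortion is unnecessary: the best hopbound possible for exact distances can be reached in almost linear time.

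\subsubsection*{Hopsets}

A \defn{$(\beta,\epsilon)$-hopset}~\cite{Coh00} is a set of weighted edges whose addition decreases no distance, and after which every distance is achieved up to a factor $1+\epsilon$ by a path of at most $\beta$ edges. The number $\beta$ is the \defn{hopbound}. The hopset is \defn{exact} if $\epsilon=0$.

The classical construction~\cite{UY91,KS97} samples about $\sqrt p$ vertices and joins every two of them by an edge weighted with their distance. This gives an exact hopset of size $p$ and hopbound $\tilde O(n/\sqrt p)$. Bodwin and Hoppenworth~\cite{BH23} proved that the tradeoff is optimal. For every $p\in[1,n^2]$ they give a graph with real weights in which every exact hopset of size at most $p$ has hopbound $\Omega(n/\sqrt{p\log n})$. What remained open is the construction time. Sampling needs a shortest-path tree from each sampled vertex, so a hopset of linear size costs $\tilde O(m\sqrt n)$. To our knowledge no polynomially faster construction was known for sparse graphs, even unweighted and undirected ones.

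Fast algorithms exist for weaker guarantees. Fineman~\cite{Fin18} gave the first nearly linear-time algorithm that reduces the diameter while preserving reachability, and Jambulapati, Liu and Sidford~\cite{JLS19} lowered the resulting diameter to $n^{1/2+o(1)}$. Cao, Fineman and Russell~\cite{CFR20} obtained $(n^{1/2+o(1)},\epsilon)$-hopsets in $\tilde O(m/\epsilon^2)$ time for polynomially bounded weights. The dependence on $\epsilon$ prevents one from choosing it small enough to make distances exact. Approximate hopsets were later used to compute exact single-source distances with span $n^{1/2+o(1)}$~\cite{CF23,RHMGZ23}, and with lower span in dense graphs~\cite{ABPS26}. The reductions from exact to approximate distances reweight the graph for one given source, and they do not produce an exact hopset.

If approximation is allowed, linear size suffices for hopbound $\tilde O(n^{1/3})$~\cite{KP22,BW23}. The fastest published construction of such hopsets takes $mn^{2/3+o(1)}$ time~\cite{BDHNR26}. Its authors point to the obstacle that we also face: flow algorithms quickly find families of long paths, but not families of long \emph{shortest} paths.

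\subsubsection*{Our results}

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with nonnegative integer weights bounded by $n^{O(1)}$, and let $1\le p\le n^2$. There is a randomized algorithm that, with high probability, outputs an exact hopset with at most $p$ edges and hopbound
\[
2^{O(\log^{0.9}n)}\cdot \frac{n}{\sqrt p}
\qquad\text{in time}\qquad
2^{O(\log^{0.9}n)}\cdot\Big(m+\frac{p\cdot\min\{m,p\}}{n}\Big).
\]
\end{theorem}

Taking $p=n$ gives size $n$, hopbound $n^{1/2+o(1)}$ and time $m^{1+o(1)}$. Taking $p=\sqrt{mn}$ gives hopbound $n^{3/4+o(1)}/m^{1/4}$, still in almost linear time. If $m=n^{1+o(1)}$, the running time is almost linear in $m+p$ for every $p$. The theorem applies to undirected graphs by treating each edge as two arcs.

Section~\ref{sec:parallel} gives a parallel version with the same work and span $n^{1/2+o(1)}$. Our analysis uses the polynomial bound on the weights, and we do not obtain a strongly polynomial algorithm.

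\subsection{Overview of the algorithm and analysis}

We describe the case of linear size and ignore $n^{o(1)}$ factors.

\subsubsection*{Previous algorithms}

The algorithms of~\cite{Fin18,JLS19,CFR20} search forward and backward from random pivots and recurse on sets of vertices that were reached by the same searches. The recursion breaks a path into pieces. Call a vertex a bridge of a piece if it is close to the piece in both directions. As long as no pivot is a bridge, breaking a piece into $\sqrt k$ parts reduces the number of nearby vertices by a factor $k$. This is the source of the bound $\sqrt n$. When a pivot is a bridge, the piece is replaced by two edges through that pivot.

\subsubsection*{Key challenge for exact hopsets}

A route through a bridge is usually a little longer than the piece, so an exact hopset cannot use it. Continuing to cut does not help either. If the nearby vertices are mostly bridges, as in a long thick tube, then $k$ cuts may reduce their number only by a factor $k$. This rate gives no useful hopbound.

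Reweighting offers a way out. If we subtract from the edge weights the distances from an earlier vertex of the path, then the piece gets length zero. Measured against this new length, the former bridges are far away. But the right reweighting depends on the path, and each vertex can afford to take part in only $n^{o(1)}$ of them.

\subsubsection*{Our algorithm}

Each subproblem has a set of vertices, a potential function, a bound $\delta$ on the reduced length of its pieces, and a bound $v$ on the size of its balls. A piece is handled in one of three ways.
\begin{enumerate}
\item If it has few bridges, it is cut by pivot searches in the manner of~\cite{JLS19,CFR20}. This reduces $v$.
\item If it has many bridges, one of them is sampled. Each sampled vertex has a short list of potentials, and we try each potential on the ball around that vertex. When one of them suits the piece, $\delta$ drops by a large factor $\kappa$ and the piece is \emph{not cut}.
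\item If no listed potential suits the piece, it is cut into about $\kappa$ shorter pieces.
\end{enumerate}
Once $\delta$ is far below $1$, a route through a bridge is exact. The recursion is organized in phases, so that the lists can be computed from only $n^{o(1)}$ sampled vertices per ball.

\subsubsection*{Key ideas of the analysis}

Suppose there are $N$ sampled vertices near the path. The heart of the paper (Theorem~\ref{thm:align}) is that the third case occurs only about $\sqrt N$ times, however many pieces there are.

Consider first an acyclic graph. Call a sequence of $\sqrt N$ sampled vertices a \emph{lane} if it is nearly a shortest path. Choose a maximal family of disjoint lanes, and give each vertex of a lane the distances from the lane's start as its potential. By maximality, at most $\sqrt N$ of the path's sampled bridges lie on no lane. The others lie on at most $\sqrt N$ lanes. Between its first and last meeting with a lane, the path is nearly tight for that lane's potential, so only a few meetings per lane can be unsuitable. Maximal families of disjoint paths are a familiar tool for hopsets~\cite{BRR10,KP22,BW23}. Here they serve only to choose potentials, and they need only be approximately shortest.

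With cycles, a path may meet a lane many times in reverse order, and then the lane's potential is useless. The same phenomenon separates the classical bounds for directed and undirected distance preservers~\cite{CE06,Bod21,HXX25}. We cluster the sampled vertices hierarchically by roundtrip distance. Two paths that are both short under the potential of a cluster cannot meet two of its subclusters in opposite orders. Hence the potentials at one level make the acyclic argument valid at the next. Where this process fails, we restart it inside the cluster. The clusters do not depend on the path, so the costs of the restarts add rather than multiply.

\section{Preliminaries}

Throughout, $G=(V,E,w)$ has no parallel edges, $m\ge n$, and the weights are integers in $[0,W]$ with $1\le W\le n^{O(1)}$. We write $\ell=\log_2 n$ and assume that $n$ is large. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$.

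\paragraph{Potentials.} In a graph with weights $w$ and distances $d$, a \defn{potential}~\cite{Joh77} is an integer function $\phi$ on the vertices such that $w_\phi(u,v)=w(u,v)+\phi(u)-\phi(v)$ is nonnegative on every edge. The resulting distances are $d_\phi(u,v)=d(u,v)+\phi(u)-\phi(v)$. The difference in length between two walks with the same endpoints does not depend on $\phi$. Neither does the \defn{roundtrip distance} $\rt(u,v)=d(u,v)+d(v,u)$. In particular $d_\phi(u,v)\le\rt(u,v)$.

\paragraph{Paths and terminals.} We write $P[a,b]$ for the subpath of $P$ from $a$ to $b$. A set $Z\subseteq V$ of \defn{terminals} is fixed, and all hopset edges join terminals. On a first reading one may take $Z=V$. A \defn{cover} of $P$ is a set of vertex-disjoint subpaths, called \defn{pieces}, that together contain all terminals of $P$. To \defn{trim} a piece is to shorten it so that it begins and ends at terminals, discarding it if it has none. A path of length at most $c\delta$ can be \defn{chopped} greedily into at most $c+1$ disjoint subpaths of length at most $\delta$ that contain all its vertices.

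\paragraph{Cells.} A \defn{cell} $J=(U,\phi)$ is an induced subgraph $G[U]$ with a potential $\phi$ on it. Its weights are $w_\phi$ and its distances are written $d_J$. Its size is its number of vertices and edges. Let $B_J^+(u,r)$ and $B_J^-(u,r)$ be the sets of terminals $y\in U$ with $d_J(u,y)\le r$ and $d_J(y,u)\le r$, respectively. For the parameter $R$ fixed below, $J$ has \defn{type} $(\delta,v)$ if
\[
|B_J^+(u,R\delta)|\le v\quad\text{and}\quad |B_J^-(u,R\delta)|\le v\qquad\text{for all }u\in U .
\]
Each cell is created with a stated type. A path \defn{fits} in it if the path lies in $G[U]$ and has $w_\phi$-length at most $\delta$. To \defn{join} $a$ to $b$ in $J$ is to add the hopset edge $(a,b)$ with weight $d_J(a,b)-\phi(a)+\phi(b)$. This is the length of a path of $G$, so it decreases no distance.

\paragraph{Bridges.} Let $S$ be a path from $a$ to $b$ that fits in a cell $J$ of type $(\delta,v)$. Its \defn{bridges} are the terminals in $B_J^+(a,R\delta/2)\cap B_J^-(b,R\delta/2)$. For the parameter $k$ fixed below, $S$ is \defn{thin} if it has at most $v/k^2$ bridges and \defn{fat} otherwise.

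\paragraph{Searches.} If every vertex of a cell is within distance $r$ of at most $Q$ sources, then running Dijkstra's algorithm to radius $r$ from every source takes $\tilde O(Q)$ times the size of the cell. The same holds for backward searches.

\paragraph{Sampling.} We use Chernoff bounds and the following form of the knockout argument of~\cite{Fin18,JLS19}.

\begin{lemma}\label{lem:tour}
Let $A$ be a set of at most $n$ elements such that, of any two distinct elements, at least one \emph{eliminates} the other. Sample each element independently with probability $q$. Then w.h.p.\ only $O(\ell/q)$ elements are eliminated by no sampled element.
\end{lemma}
\begin{proof}
If $z$ elements each have fewer than $s$ eliminators, then $\binom z2\le zs$, so $z\le 2s+1$. For $s=\Theta(\ell/q)$, every other element has a sampled eliminator w.h.p.
\end{proof}

\section{Algorithm}\label{sec:alg}

The algorithm repeatedly applies a procedure \textsc{Refine}, which replaces a cell by cells whose balls are smaller by a factor $K$. It uses two subroutines. \textsc{Separate} handles thin paths, and \textsc{Align} supplies potentials for fat ones.

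\paragraph{Parameters.} Let
\[
k=2^{\lceil \ell^{0.5}\rceil},\qquad R=k^3,\qquad \kappa=2^{\lceil \ell^{0.7}\rceil},\qquad I=\lceil \ell^{0.4}\rceil,\qquad K=k^I=2^{\Theta(\ell^{0.9})}.
\]

\paragraph{Separating by labels.} The input of \textsc{Separate} is a cell $J$ of type $(\delta,v)$ with $v\ge k^2$. It runs $\Theta(\ell)$ independent trials and outputs the cells of all of them. A trial has two rounds.
\begin{enumerate}
\item Make each terminal of $J$ a pivot with probability $q_1=\sqrt k/v$. Choose $r_1$ uniformly from $[R\delta/8,R\delta/4]$. A pivot $y$ gives a vertex $u$ the label $y^+$ if $d_J(y,u)\le r_1$, and the label $y^-$ if $d_J(u,y)\le r_1$. Vertices with the same labels form a \defn{class}.
\item Sample new pivots with probability $q_2=ck\ell/v$, for a large constant $c$. Choose $r_2$ uniformly from $[R\delta/32,R\delta/16]$. Assign new labels in the same way with radius $r_2$, except that a pivot labels only vertices of its own class. Delete every vertex that receives both labels from one of these pivots.
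\end{enumerate}
Each group of remaining vertices with identical labels becomes a cell, with the potential of $J$ and stated type $(\delta/32,v/k)$.

\paragraph{Lists of potentials.} The input of \textsc{Align} is a cell $J_0$, a set $X$ of its vertices, and numbers $1\le\rho\le\Delta\le n^{O(1)}$. In this paragraph $w$ and $d$ denote weights and distances in $J_0$. For $y\in X$ let
\[
\pi_y(u)=\min\{d(y,u),\lfloor R\Delta\rfloor\},
\]
which is a potential on $J_0$. The output is a list $\Phi(x)$ of potentials for each $x\in X$.

Let $P$ be a shortest path of $J_0$ of length at most $\Delta$. A \defn{stop} on $P$ is a pair $(S,x)$, where $S=P[a,b]$, $x\in X$, and
\begin{equation}\label{eq:stop}
d(a,x)+d(x,b)\le d(a,b)+\rho .
\end{equation}
A \defn{track} is a sequence of stops on one such path whose subpaths are vertex-disjoint and appear in order. The stop $(S,x)$ is \defn{served} if $w_\psi(S)\le\rho/\kappa^2$ for some $\psi\in\Phi(x)$. We prove the following in Section~\ref{sec:align}.

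\begin{theorem}\label{thm:align}
Suppose every vertex of $J_0$ has at most $N\le K^{O(1)}$ members of $X$ within distance $R\Delta$ in each direction. Then \textsc{Align} takes $K^{O(1)}$ times the size of $J_0$. Each list has at most $k^2$ potentials, each of them zero or of the form $\pi_y$. W.h.p., every track has at most $2^{O(\ell^{0.8})}\sqrt N$ unserved stops.
\end{theorem}

\paragraph{Explanation of Algorithms~\ref{alg:hopset} and~\ref{alg:refine}.} \textsc{Refine} keeps families $\cJ_{i,j}$ of cells. The index $i$ counts reductions of the ball size, and $j$ counts reductions of the length by $\kappa$. The cells of $\cJ_{i,j}$ have stated type $(\delta_{i,j},v_i)$, where
\[
\delta_{i,j}=\frac{\Delta}{R\cdot 32^i\kappa^j},\qquad v_i=\frac{\nu}{k^i}.
\]
The algorithm does not know which case applies to a given path, so it creates cells for all cases. Note that \textsc{Align} is always run on the cell $J_0$ with which \textsc{Refine} was called. It can therefore use distances between vertices that now lie in different cells.

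\begin{algorithm}[ht]
\caption{Exact hopset on terminals $Z$, with a ball-size threshold $t\ge K^2$.}\label{alg:hopset}
\begin{algorithmic}[1]
\Function{Hopset}{$G,Z,t$}
\State $\nu\gets|Z|$; \ $\cJ\gets\{(V,0)\}$, with type $(nW,\nu)$
\While{$\nu>t$}
\State replace each $J_0\in\cJ$ by the cells of \Call{Refine}{$J_0$}; \ $\nu\gets\nu/K$
\EndWhile
\For{each $J\in\cJ$, of type $(\delta,\nu)$, and each terminal $a$ of $J$}
\State join $a$ to every $b\in B_J^+(a,\delta)$ in $J$\label{line:final}
\EndFor
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{One phase, on a cell $J_0=(U_0,\phi_0)$ of type $(\Delta,\nu)$ with $\nu\ge K^2$.}\label{alg:refine}
\begin{algorithmic}[1]
\Function{Refine}{$J_0$}
\State $\cJ_{0,0}\gets\{J_0\}$; all other families are empty
\For{each $(i,j)$ with $i<I$ and $\cJ_{i,j}\neq\emptyset$, in increasing order of $i+j$}
\State $\rho\gets R\delta_{i,j}$; put each terminal of $J_0$ in a new set $X$ with probability $k^3/v_i$
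\If{$\rho\ge1$} $\Phi\gets$ \Call{Align}{$J_0,X,\rho,\Delta$}\EndIf
\For{each $J=(U,\phi)\in\cJ_{i,j}$}
\State add the cells of \Call{Separate}{$J$} to $\cJ_{i+1,j}$\label{line:sep}
\If{$\rho<1$}
\For{each $x\in X\cap U$}
\State in $J$, join all of $B^-_J(x,0)$ to $x$, and $x$ to all of $B^+_J(x,0)$\label{line:hub}
\EndFor
\Else
\State add $J$ to $\cJ_{i,j+1}$\label{line:copy}
\For{each $x\in X\cap U$ and $\psi\in\Phi(x)$}
\State add $(\{u\in U: d_J(u,x)\le\rho\},\ \phi_0+\psi)$ to $\cJ_{i,j+1}$\label{line:ball}
\EndFor
\EndIf
\EndFor
\EndFor
\State \Return the cells of $\bigcup_j\cJ_{I,j}$
\EndFunction
\end{algorithmic}
\end{algorithm}

\section{Analysis}

Call a piece \defn{shortcut} if at most two hopset edges lead from its first vertex to its last, with the same total length as the piece. This section proves the following statement, assuming Theorem~\ref{thm:align}, and derives Theorem~\ref{thm:main} from it.

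\begin{theorem}\label{thm:hopset}
There is $\gamma=2^{O(\ell^{0.9})}$ such that the following hold w.h.p.\ for \textsc{Hopset}$(G,Z,t)$.
\begin{enumerate}
\item[(a)] It adds at most $\gamma|Z|t$ edges.
\item[(b)] It runs in time $\gamma mt$. If $Z=V$, it also runs in time $\gamma(m+nt^2)$.
\item[(c)] Any fixed shortest path of $G$ has a cover by at most $\gamma(1+\sqrt{|Z|/t})$ shortcut pieces.
\end{enumerate}
\end{theorem}

\subsection{Running Time and Hopset Size}

We first check that the stated types are correct, since they control the cost of all searches.

\begin{lemma}\label{lem:type}
W.h.p., every cell output by \textsc{Separate} has type $(\delta/32,v/k)$.
\end{lemma}
\begin{proof}
Fix a trial, its first round, the radius $r_2$, and a vertex $u$. Let $A$ be the set of terminals $y$ in the class of $u$ with $d_J(y,u)\le r_2$. Say that $y$ eliminates $y'$ unless $d_J(y,y')\le r_2<d_J(y',y)$. Of any two members of $A$, at least one eliminates the other.

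Suppose that $u$ is not deleted and that $y\in A$ is a second-round pivot. Then $u$ has the label $y^+$ and not the label $y^-$. The same holds for every $y'$ in the output cell of $u$, so $y$ does not eliminate such a $y'$. By Lemma~\ref{lem:tour}, the cell contains $O(\ell/q_2)$ members of $A$, which is at most $v/k$ if $c$ is large. Distances in the cell are at least those in $J$, and $r_2\ge R\delta/32$. This bounds the backward balls. Forward balls are symmetric.
\end{proof}

\begin{lemma}\label{lem:cost}
W.h.p., all cells created by \textsc{Refine} have their stated types, and each vertex lies in $2^{O(\ell^{0.8})}$ of them. The running time is $K^{O(1)}$ times the size of $J_0$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:type} covers line~\ref{line:sep}. Decreasing $\delta$ keeps a type valid, which covers $\cJ_{0,0}$ and line~\ref{line:copy}. A cell from line~\ref{line:ball} has at most $v_i$ terminals in all.

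Fix $(i,j)$. The set $X$ is independent of the cells in $\cJ_{i,j}$. So w.h.p.\ each ball of radius $\rho$ in such a cell contains at most $2k^3$ members of $X$. Likewise each ball of radius $R\Delta$ in $J_0$ contains at most
\[
N_i=2k^{i+3}=K^{O(1)}
\]
of them, so Theorem~\ref{thm:align} applies. In \textsc{Separate}, each vertex is reached by $O(k\ell)$ pivots per trial.

A vertex of $J$ enters $O(\ell)$ cells in line~\ref{line:sep}, and at most $1+2k^5$ cells in lines~\ref{line:copy} and~\ref{line:ball}. It therefore lies in at most $2^{i+j}\,O(\ell)^i\,(3k^5)^j$ cells of $\cJ_{i,j}$. We have $i\le I$. The index $j$ grows only while $\rho\ge 1$, so $j=O(\log(nW)/\log\kappa)=O(\ell^{0.3})$. The count is thus $2^{O(\ell^{0.8})}$, even after summing over all $(i,j)$. The time bound follows from the bounds on the searches.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopset}(a) and (b)]
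There are $O(\ell^{0.1})$ phases, so each vertex, and hence each edge, lies in $2^{O(\ell^{0.9})}$ cells overall. Each phase changes a potential by at most $RnW$, so all numbers stay polynomially bounded.

For each terminal of a cell, line~\ref{line:hub} adds at most $4k^3\le t$ edges and line~\ref{line:final} adds at most $t$. This gives (a). The phases take $2^{O(\ell^{0.9})}m$ time. In line~\ref{line:final} each vertex is reached by at most $t$ searches, which gives the first bound in (b). For the second, delete from each final cell the edges longer than $\delta$. If $Z=V$, every vertex then has at most $t$ outgoing edges.
\end{proof}

\subsection{Hopbound}

The next lemma is a distance-limited version of the argument of~\cite{JLS19}; see also~\cite{CFR20}. The first round of \textsc{Separate} leaves few terminals near the path. The second round can then sample at a higher rate without cutting the path much more often.

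\begin{lemma}\label{lem:thin}
Let $S$ be a fixed thin path that fits in $J$. W.h.p., $S$ has a cover by $O(\sqrt k\,\ell^2)$ pieces, each of which fits in a cell output by \textsc{Separate}$(J)$.
\end{lemma}
\begin{proof}
It suffices to show that one trial succeeds with probability at least $1/2$. Let $S$ run from $a$ to $b$, and write $d=d_J$. Only terminals of $B^+_J(a,R\delta)\cup B^-_J(b,R\delta)$ can label a vertex of $S$, and there are at most $2v$ of them.

\emph{Labels are monotone.} Consider an edge $(u,u')$ of $S$ and a pivot $y$ with radius $r$. We have $d(y,u)\le r<d(y,u')$ only if $r$ falls in an interval no longer than the edge. The same holds for $d(u',y)\le r<d(u,y)$. The radius is uniform in an interval of length at least $R\delta/32$. So the probability that either event occurs for some edge of $S$ and some pivot is $O((q_1+q_2)v/R)=o(1)$. Assume that neither occurs.

Then along $S$ a first-round label $y^+$ is never lost and $y^-$ is never gained. The first round therefore splits $S$ into runs that lie in distinct classes, and w.h.p.\ there are $O(\sqrt k)$ runs. Each second-round pivot labels at most one run and cuts it at most twice.

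\emph{Few second-round pivots label $S$.} Put $r'=R\delta/16$. Let $A$ be the set of terminals $y$ that are not bridges and have $d(y,u)\le r'$ for some $u\in S$. Let $f(y)$ be the first such $u$. Say that $y$ \emph{survives} if it is in the same class as some such $u$. No $y\in A$ has $d(u,y)\le r_1$ for a vertex $u\in S$, since it would then be a bridge. Take distinct $y,y'\in A$ with $f(y)$ no later than $f(y')$.
\begin{itemize}
\item Suppose $d(y,y')>r_1$. As a first-round pivot, $y$ gives the label $y^+$ to all of $S$ from $f(y')$ on, because $r'+\delta\le r_1$. It does not give that label to $y'$, so $y'$ does not survive.
\item Suppose $d(y,y')\le r_1$. As a first-round pivot, $y'$ gives its minus label to $y$ and to no vertex of $S$. So $y$ does not survive.
\end{itemize}
By Lemma~\ref{lem:tour}, $O(\ell/q_1)$ members of $A$ survive w.h.p. The same bound holds with all edges reversed. A second-round pivot that labels $S$ is one of these survivors or a bridge. So w.h.p.\ the number of such pivots is $O(q_2(\ell/q_1+v/k^2))=O(\sqrt k\,\ell^2)$.

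\emph{Conclusion.} A vertex of $S$ is deleted only if some second-round pivot is a bridge. This has probability at most $q_2v/k^2=o(1)$. Otherwise $S$ splits into $O(\sqrt k\,\ell^2)$ subpaths, each inside an output cell. Chop each into at most $33$ pieces of length at most $\delta/32$.
\end{proof}

\begin{lemma}\label{lem:phase}
Let $P$ be a fixed shortest path of $G$ that fits in $J_0$. W.h.p., $P$ has a cover by $2^{O(\ell^{0.8})}\sqrt K$ pieces, each of which is shortcut or fits in a cell returned by \textsc{Refine}$(J_0)$.
\end{lemma}
\begin{proof}
We follow a cover of $P$ through the procedure. Every piece that is not yet shortcut is assigned to a cell in which it fits. To begin, chop $P$ into at most $R+1$ pieces that fit in the cell of $\cJ_{0,0}$. The pieces assigned to $\cJ_{i,j}$ are determined before the random choices for $(i,j)$ are made.

Let $S$ be a piece assigned to $J\in\cJ_{i,j}$ with $i<I$. Trim it, and let it run from $a$ to $b$. Put $\delta=\delta_{i,j}$. A fat path has more than $v_i/k^2$ bridges, so w.h.p.\ every fat suffix of $S$ has a bridge in $X$.

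\emph{Case 1: $S$ is thin.} Apply Lemma~\ref{lem:thin} and assign the new pieces to $\cJ_{i+1,j}$.

\emph{Case 2: $S$ is fat and $\rho<1$.} Let $x\in X$ be a bridge. Lengths in $J$ are integers, so $d_J(a,x)$, $d_J(x,b)$ and the length of $S$ in $J$ are all zero. Line~\ref{line:hub} therefore shortcuts $S$.

\emph{Case 3: $S$ is fat and $\rho\ge1$.} Split $S$ into a prefix $S'$ and its longest thin suffix, which may be empty. Apply Lemma~\ref{lem:thin} to the suffix. Let $u$ be the last vertex of $S'$. Then $S[u,b]$ is fat, so it has a bridge $x\in X$.

Every vertex of $S'$ reaches $x$ within distance $\delta+\rho/2\le\rho$. Hence $S'$ lies in each cell that line~\ref{line:ball} creates for $x$. The walk that follows $S'$ and continues through $x$ to $b$ is at most $\rho$ longer than $S$. That walk also lies in $J_0$, and the difference does not depend on the potential. So $(S,x)$ is a stop on $P$.

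If this stop is served, then $S'$ has length at most $\rho/\kappa^2\le\delta/\kappa$ in one of those cells, and we assign it there. If not, we chop $S'$ into at most $\kappa+1$ pieces and assign them to the copy of $J$ made in line~\ref{line:copy}.

\emph{Counting.} Let $T_{i,j}$ be the number of pieces assigned to $\cJ_{i,j}$. These pieces are disjoint, so the stops that arise at $(i,j)$ form a single track, even though they come from different cells. By Theorem~\ref{thm:align}, at most $2^{O(\ell^{0.8})}\sqrt{N_i}$ of them are unserved. Hence, for $(i,j)\ne(0,0)$,
\[
T_{i,j}\le O(\sqrt k\,\ell^2)\,T_{i-1,j}+T_{i,j-1}+2^{O(\ell^{0.8})}k^{i/2},
\]
where terms with a negative index are zero. Dividing by $k^{i/2}$ and using induction gives
\[
T_{i,j}\le O(\ell^2)^{i+j}\,2^{O(\ell^{0.8})}k^{i/2}\le 2^{O(\ell^{0.8})}\sqrt K .
\]
Summing over all $(i,j)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopset}(c)]
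The path fits in the initial cell. Apply Lemma~\ref{lem:phase} in every phase to every piece that is not yet shortcut. If there are $r\geq 1$ phases, then $r=O(\ell^{0.1})$ and $K^r\le K|Z|/t$. The final number of pieces is at most
\[
\big(2^{O(\ell^{0.8})}\sqrt K\big)^r\le 2^{O(\ell^{0.9})}\sqrt{|Z|/t}.
\]
A trimmed piece that fits in a final cell is a shortest path of that cell, so line~\ref{line:final} shortcuts it.
\end{proof}

\subsection{Exactness}

No added edge is shorter than the distance between its endpoints, and a shortcut piece keeps its length. It remains to choose $Z$ and $t$ and to count the edges between pieces.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix one shortest path for each connected pair. By a union bound, Theorem~\ref{thm:hopset}(c) holds for all of them. Let $q=p/(2\gamma K^2n)$.

If $q\ge1$, take $Z=V$ and $t=p/(\gamma n)$. At most $p$ edges are added. Consecutive pieces are joined by single edges of $G$, so the hopbound is $O(\gamma(1+\sqrt{n/t}))=2^{O(\ell^{0.9})}n/\sqrt p$. The time bound is Theorem~\ref{thm:hopset}(b).

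If $K^2/n\le q<1$, take $t=K^2$ and make each vertex a terminal with probability $q$. W.h.p.\ $|Z|\le2qn$, so at most $p$ edges are added. Also w.h.p., no fixed path has more than $O(\ell/q)$ consecutive nonterminals. The hopbound is thus $O(\gamma\sqrt{qn}\cdot\ell/q)=2^{O(\ell^{0.9})}n/\sqrt p$, and the time is $\gamma K^2m$.

If $q<K^2/n$, then $p=2^{O(\ell^{0.9})}$ and the empty hopset suffices.
\end{proof}

\section{Choosing the Potentials}\label{sec:align}

This section describes \textsc{Align} and proves Theorem~\ref{thm:align}. All weights and distances are those of $J_0$, and members of $X$ are called \defn{points}. We may assume $N\le n$. Let
\[
\lambda=24\ell,\qquad g=\lceil\ell^{0.1}\rceil,\qquad \mu=(4\lambda)^g,\qquad L=\lceil\ell^{0.2}\rceil .
\]
Then $\mu$ exceeds every fixed power of $\ell$, while $\mu^{L+3}\le k$. The \defn{excess} of a triple is $\ex(x,y,z)=d(x,y)+d(y,z)-d(x,z)$. By the triangle inequality,
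\begin{equation}\label{eq:between}
\rt(x,y)\le\rt(x,z)+\ex(x,y,z).
\end{equation}

\subsection{Algorithm Description}

We begin by searching from every point to radius $R\Delta$. This yields all potentials $\pi_y$ and all distances used below.

\paragraph{Clusters.} Let $H\ge0$ be the least integer with $\rho\mu^H\ge\Delta$. For an offset $o\in\{0,\dots,g-1\}$, define scales $\rho_h=\rho(4\lambda)^o\mu^{H-h}$ for $0\le h\le H$. They satisfy
\[
\Delta\le\rho_0\le\mu^2\Delta,\qquad \rho_{h+1}=\rho_h/\mu,\qquad \rho\le\rho_H\le\mu\rho,\qquad 2\lambda\rho_0\le R\Delta .
\]
A set of points is \defn{gapped} if, for some offset, no two of its points have roundtrip distance in any interval $(\rho_h,\lambda\rho_h]$. The next lemma uses the random partition of~\cite{CKR05} and a telescoping argument as in~\cite{MN07}.

\begin{lemma}\label{lem:gap}
W.h.p., we can partition $X$ into $O(\ell N^{1/g})=2^{O(\ell^{0.8})}$ gapped sets in $K^{O(1)}|X|$ time.
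\end{lemma}
\begin{proof}
Choose a random offset and, for each $h$, an independent random order of $X$. The level-$h$ leader of $x$ is the first point in that order within roundtrip distance $2\lambda\rho_h$ of $x$. Keep $x$ if, for every $h$, its leader is within roundtrip distance $\rho_h/2$.

Two kept points with the same leader have roundtrip distance at most $\rho_h$. If $x$ has an earlier leader than $y$, then that leader is at roundtrip distance more than $2\lambda\rho_h$ from $y$, so $\rt(x,y)>\lambda\rho_h$. The kept set is therefore gapped.

Let $b(r)$ be the number of points within roundtrip distance $r$ of $x$. Given the offset, $x$ is kept with probability $\prod_h b(\rho_h/2)/b(2\lambda\rho_h)$. The product of these probabilities over all $g$ offsets telescopes and is at least $1/N$. By the inequality of arithmetic and geometric means, $x$ is kept with probability at least $N^{-1/g}$. Repeat $O(\ell N^{1/g})$ times, and assign each point to the first repetition that keeps it.
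\end{proof}

We process each gapped set $Y$ separately. On $Y$ the condition $\rt(x,y)\le\rho_h$ is an equivalence relation. Its classes are the \defn{level-$h$ clusters}. They are nested, and each has at most $N$ points. Fix an arbitrary point of each cluster as its \defn{center}.

\paragraph{Schemes.} A \defn{scheme} $(C,f,\psi)$ consists of a set $C$, a first level $f$, and a potential $\psi$. We use the following schemes.
\begin{itemize}
\item The \defn{root scheme} $(Y,0,0)$. For this scheme put $\|C\|=2N$.
\item For each level-$h$ cluster $C$ with $h\le H-L$, the scheme $(C,h+L,0)$. Call a level-$(h+L)$ cluster in $C$ \defn{big} if it has at least $|C|/k$ points. We also use $(C,h+L,\pi_c)$ for the center $c$ of each big cluster. For these schemes put $\|C\|=|C|$.
\end{itemize}
For $h=f,\dots,H$ in turn, a scheme assigns a potential $\phi_B$ to each level-$h$ cluster $B\subseteq C$, as described next. The list $\Phi(x)$ consists of the zero potential and all potentials that any scheme assigns to the level-$H$ cluster of $x$.

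\paragraph{Lanes.} Fix a scheme and a level $h\ge f$. Let $y,z$ be centers of distinct level-$h$ clusters in $C$, and let $e$ be the first level in $[f,h]$ at which they lie in different clusters. Their \defn{guide} is $(\phi,e)$, where $\phi=\psi$ if $e=f$, and otherwise $\phi=\phi_B$ for their common level-$(e-1)$ cluster $B$. Note that $\rt(y,z)>\lambda\rho_e$. The ordered pair $(y,z)$ is \defn{legal} if $d_\phi(y,z)\le6\rho_e$.

A \defn{$0$-lane} is a legal pair. For $t\geq1$, a \defn{$t$-lane} is a sequence $u_0,\dots,u_{2^t}$ of centers, with middle element $u=u_{2^{t-1}}$, such that
\begin{itemize}
\item the halves $u_0,\dots,u$ and $u,\dots,u_{2^t}$ are $(t-1)$-lanes, and
\item $(u_0,u_{2^t})$ is legal and $\ex(u_0,u,u_{2^t})\le6\rho_h$.
\end{itemize}
This recursive definition has two purposes. Errors accumulate only over $t$ levels rather than $2^t$ steps, and lanes can be found by dynamic programming.

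For each power of two $s\le\|C\|$, the level-$h$ clusters in $C$ with size in $[s,2s)$ form \defn{size class} $s$. Let $t\ge1$ be least with $2^t\ge\sqrt{\|C\|/s}$, so that $t\le\ell$. Among the centers of this size class, choose a maximal family of pairwise disjoint $t$-lanes. A cluster whose center lies on a chosen lane starting at $u_0$ receives the potential $\pi_{u_0}$. All other clusters receive zero.

\subsection{Analysis}

\begin{lemma}\label{lem:lane}
A $t$-lane at level $h$, with $1\le t\le\ell$, has the following properties.
\begin{enumerate}
\item[(a)] Any three elements, taken in order, have excess at most $18t\rho_h$.
\item[(b)] Its elements are distinct. If two of them lie in one cluster, so do all elements between them.
\item[(c)] If $y$ precedes $z$ and their guide is $(\phi,e)$, then $d_\phi(y,z)\le12t\rho_e$.
\item[(d)] If $y$ precedes $z$, then $d(y,z)\le12t\rho_0$.
\end{enumerate}
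\end{lemma}
\begin{proof}
(a) Mark any $r$ positions. We claim that the shortest walk from $u_0$ to $u_{2^t}$ through the marked elements, in order, has length at most $d(u_0,u_{2^t})+6rt\rho_h$. This is clear if $r=0$ or $t=0$. Otherwise make the walk pass through the middle element as well, and apply induction to the two halves. Now take $r=3$, with marks $x,y,z$. Since $d(u_0,u_{2^t})\le d(u_0,x)+d(x,z)+d(z,u_{2^t})$, the bound on $\ex(x,y,z)$ follows.

(b) Let $y,z$ lie in one level-$h'$ cluster with $h'\le h$, and let $u$ lie between them. By \eqref{eq:between} and (a), $\rt(y,u)\le\rho_{h'}+18t\rho_h\le\lambda\rho_{h'}$. As $Y$ is gapped, $u$ lies in the same cluster. Consecutive elements are centers of distinct level-$h$ clusters, so the case $h'=h$ shows that no element repeats.

(c) Split the stretch from $y$ to $z$ into at most $2t$ dyadic intervals. The endpoints of each form a legal pair. If $e>f$, then by (b) all these endpoints lie in the common level-$(e-1)$ cluster of $y$ and $z$. So each pair either has guide $(\phi,e)$ or lies in one level-$e$ cluster. In both cases its $d_\phi$-distance is at most $6\rho_e$.

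(d) If $y$ and $z$ share a level-$0$ cluster, then $d(y,z)\le\rho_0$. Otherwise we are in the root scheme, their guide is $(0,0)$, and (c) applies.
\end{proof}

We next record how the points of a track inherit the geometry of its path. Write the stops as $(S_i,x_i)$ with $S_i=P[a_i,b_i]$, and assume that all $x_i$ lie in $Y$. Any subsequence of a track is again a track.

\begin{lemma}\label{lem:track}
There are numbers $D_i$ such that, for all $i<j<l$ and every potential $\phi$:
\begin{enumerate}
\item[(a)] $|d(x_i,x_j)-(D_j-D_i)|\le\rho$, and hence $\ex(x_i,x_j,x_l)\le3\rho$;
\item[(b)] $w_\phi(P[b_i,a_j])-2\rho\le d_\phi(x_i,x_j)\le w_\phi(P[a_i,b_j])+2\rho$;
\item[(c)] if $x_i$ and $x_l$ lie in one cluster, so does $x_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two inequalities, which hold for every $\phi$ because $P$ is a shortest path:
\begin{align*}
d_\phi(x_i,x_j)&\le d_\phi(x_i,b_i)+w_\phi(P[b_i,a_j])+d_\phi(a_j,x_j),\\
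w_\phi(P[a_i,b_j])&\le d_\phi(a_i,x_i)+d_\phi(x_i,x_j)+d_\phi(x_j,b_j).
\end{align*}
For (a), take $\phi=0$ and $D_i=d(a_1,a_i)+d(a_i,x_i)$, and bound $d(x_i,b_i)$ and $d(x_j,b_j)$ by \eqref{eq:stop}. For (b), note that \eqref{eq:stop} also holds for $d_\phi$. So $d_\phi(a_i,x_i)$ and $d_\phi(x_i,b_i)$ are at most $w_\phi(S_i)+\rho$, and likewise for $j$. Part (c) follows from (a) and \eqref{eq:between}, since $Y$ is gapped.
\end{proof}

A track \defn{obeys} the scheme $(C,f,\psi)$ if its points lie in $C$ and $d_\psi(x_i,x_j)\le4\rho_f$ for all $i<j$. For $h\ge f$, its stops in a level-$h$ cluster $B$ form a \defn{visit} to $B$. They are consecutive by Lemma~\ref{lem:track}(c). The \defn{span} of a visit runs along $P$ from the start of its first subpath to the end of its last. Spans at the same level are disjoint. The visit is \defn{good} if its span has $w_{\phi_B}$-length at most $\sigma_h$, where
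\[
\sigma_h=\rho_{h+1}\ \text{ for }h<H,\qquad \sigma_H=\rho/\kappa^2 .
\]
Otherwise it is \defn{bad}. A visit is \defn{live} if the visits containing it at levels $f,\dots,h-1$ are all good.

Every stop in a good level-$H$ visit is served. So every unserved stop lies in a live bad visit, and the next lemma counts those. Put $M_h=2\lambda\mu$ for $h<H$, and $M_H=2\lambda\mu\kappa^2$.

\begin{lemma}\label{lem:visits}
A track that obeys $(C,f,\psi)$ has at most $M_h\sqrt{\|C\|/s}$ live bad visits at level $h$ in size class $s$.
\end{lemma}
\begin{proof}
List the centers of the live visits at this level and in this size class, in track order.

\emph{Few of them lie on no chosen lane.} Take two of them, with guide $(\phi,e)$, and points $x_i,x_j$ from the two visits. If $e=f$, then $d_\phi(x_i,x_j)\le4\rho_e$ because the track obeys the scheme. If $e>f$, both stops lie in one good visit at level $e-1$, and Lemma~\ref{lem:track}(b) gives $d_\phi(x_i,x_j)\le\rho_e+2\rho\le3\rho_e$. Passing from the points to the centers adds at most $2\rho_h\le2\rho_e$. So every ordered pair in the list is legal.

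Passing from a point to its center changes an excess by at most their roundtrip distance. So every ordered triple in the list has excess at most $3\rho+3\rho_h\le6\rho_h$. Any $2^t+1$ listed centers therefore form a $t$-lane. By maximality, at most $2^t$ of them lie on no chosen lane.

\emph{Few chosen lanes meet the list.} The clusters of each lane contain at least $s2^t$ points, and the lanes are disjoint. So at most $\|C\|/(s2^t)$ lanes meet the list. This is immediate if $C$ is a cluster. For the root scheme, Lemmas~\ref{lem:lane}(d) and~\ref{lem:track}(b) show that each of these points is within distance $\lambda\rho_0\le R\Delta$ from the first point of the track or to its last point. There are at most $2N$ such points.

\emph{Each lane accounts for few bad visits.} Fix a chosen lane, starting at $u_0$. Its common centers with the list occur in the same order in both. Indeed, if $y,z$ with guide $(\phi,e)$ occurred in opposite orders, then legality and Lemma~\ref{lem:lane}(c) would give
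\[
\rt(y,z)=d_\phi(y,z)+d_\phi(z,y)\le(6+12t)\rho_e\le\lambda\rho_e ,
\]
a contradiction.

Suppose there are at least two common centers, and let $y$ and $z$ be the first and last. Put $\pi=\pi_{u_0}$. By Lemma~\ref{lem:lane}(d), $\pi$ equals $d(u_0,\cdot)$ on the lane, so $d_\pi(y,z)=\ex(u_0,y,z)\le18t\rho_h$. Let $i$ be the last stop of the visit with center $y$, and $j$ the first stop of the visit with center $z$. By Lemma~\ref{lem:track}(b),
\[
w_\pi(P[b_i,a_j])\le18t\rho_h+2\rho_h+2\rho\le\lambda\rho_h .
\]
The spans of the other common visits are disjoint parts of this subpath, and their clusters all received $\pi$. So the lane accounts for at most $2+\lambda\rho_h/\sigma_h$ bad visits.

Altogether the number of live bad visits is at most
\[
2^t+\Big(2+\frac{\lambda\rho_h}{\sigma_h}\Big)\frac{\|C\|}{s2^t}\le\Big(4+\frac{\lambda\rho_h}{\sigma_h}\Big)\sqrt{\frac{\|C\|}{s}}\le M_h\sqrt{\frac{\|C\|}{s}} . \qedhere
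\]
\end{proof}

A bad visit is itself a track inside a cluster, and the schemes of that cluster get a fresh chance to serve it. Let $\mathrm{un}(B)$ be the largest number of unserved stops in any track whose points all lie in $B$. Define
\[
\eta=\frac{\log(3\mu^L)}{\log k},\qquad A(h,z)=\kappa^5\,\mu^{2(H-h)/L}\,z^{\eta}.
\]

\begin{lemma}\label{lem:restart}
Every level-$h$ cluster $C$ satisfies $M_h\cdot\mathrm{un}(C)\le A(h,|C|)\sqrt{|C|}$.
\end{lemma}
\begin{proof}
We use downward induction on $h$. First, suppose the lemma holds at all levels from $f$ on. Consider a track that obeys a scheme $(C,f,\psi)$ and visits only clusters of size at most $z$ at these levels. A live bad visit at level $h'$ in size class $s$ contains at most $A(f,z)\sqrt{2s}/M_{h'}$ unserved stops. Summing Lemma~\ref{lem:visits} over levels and size classes, the track has at most
\begin{equation}\label{eq:obey}
\Lambda\,A(f,z)\sqrt{\|C\|}
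\end{equation}
unserved stops, where $\Lambda=\sqrt2\,(H+1)(\ell+1)=O(\ell^2)$.

\emph{Base case: $h>H-L$.} Take a track in $C$. By Lemma~\ref{lem:track}(b), its subpaths other than the first and last have total length at most $3\rho_h\le3\mu^L\rho$. The zero potential is on every list, so $\mathrm{un}(C)\le2+3\mu^L\kappa^2$. Hence $M_h\cdot\mathrm{un}(C)\le\kappa^5$.

\emph{Inductive step: $h\le H-L$.} Put $f=h+L$. Split a track in $C$ just before its first stop in a big level-$f$ cluster. Either part may be empty.

Let $x$ be the point of that stop and $c$ the center of its level-$f$ cluster. For $i<j$ in the second part,
\[
d_{\pi_c}(x_i,x_j)=\ex(c,x_i,x_j)\le\ex(x,x_i,x_j)+\rt(c,x)\le3\rho+\rho_f\le4\rho_f .
\]
So the second part obeys $(C,f,\pi_c)$.

In the first part, any two of the numbers $D_i$ differ by at most $\rho_h+\rho\le2\mu^L\rho_f$. Group its stops by the value of $\lfloor D_i/\rho_f\rfloor$. This gives at most $3\mu^L$ tracks. Each obeys $(C,f,0)$ by Lemma~\ref{lem:track}(a), and each visits only clusters of size below $|C|/k$.

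Since $k^\eta=3\mu^L$, the bound \eqref{eq:obey} gives
\[
\mathrm{un}(C)\le\Lambda\sqrt{|C|}\,\Big(A(f,|C|)+3\mu^LA(f,|C|/k)\Big)=2\Lambda\,A(f,|C|)\sqrt{|C|}.
\]
Finally, $2\Lambda M_h\le\mu^2$ and $\mu^2A(f,|C|)=A(h,|C|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:align}]
Split a track according to the gapped sets of Lemma~\ref{lem:gap}. Each part has $d(x_i,x_j)\le\Delta+2\rho\le4\rho_0$ for $i<j$, so it obeys the root scheme of its set. By \eqref{eq:obey} it has at most $\Lambda A(0,N)\sqrt{2N}$ unserved stops. We have $\mu^H\le\mu\Delta\le n^{O(1)}$, so $\mu^{2H/L}=2^{O(\ell^{0.8})}$. We also have $\eta=O(\ell^{-0.1})$ and $\log N=O(\ell^{0.9})$, so $N^\eta=2^{O(\ell^{0.8})}$. Thus $A(0,N)=2^{O(\ell^{0.8})}$. Summing over the gapped sets gives the bound on unserved stops.

A cluster contains at most $k$ big clusters. So a point takes part in at most $(H+1)(k+1)+1$ schemes, and $|\Phi(x)|\le k^2$.

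To find a maximal family of lanes, consider each center $u_0$ once, and take a lane that starts at $u_0$ and uses only unused centers, if there is one. By Lemma~\ref{lem:lane}(d), such a lane lies among the at most $N$ points within distance $R\Delta$ of $u_0$. For $t'=0,\dots,t$, compute which pairs of unused centers among these are the endpoints of a $t'$-lane. This takes $O(tN^3)$ time, and a lane can be read off from the tables. The total time is $K^{O(1)}$ times the size of $J_0$.
\end{proof}

\section{Parallel Algorithm}\label{sec:parallel}

The only steps with long chains of dependencies are the searches. For these we use the following result of Cao and Fineman~\cite{CF23} and of Rozho\v{n}, Haeupler, Martinsson, Grunau and Zuzic~\cite{RHMGZ23}. In a directed graph with polynomially bounded nonnegative integer weights, exact single-source distances can be computed w.h.p.\ with $\tilde O(m)$ work and $n^{1/2+o(1)}$ span.

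\subsection{Algorithm Description}

\paragraph{Searches.} Every batch of searches in our algorithm has a radius $r$ and a known bound $Q$ on the number of sources within distance $r$ of any vertex. Run $O(Q\ell)$ independent trials in parallel. In each trial, select every source with probability $1/(2Q)$ and compute each vertex's nearest selected source and the distance from it.

One single-source computation suffices for a trial. Multiply all weights by $n+1$, and connect a new vertex to each selected source by an edge whose weight is that source's index in $\{1,\dots,n\}$. If $d(y,u)\le r$, then with probability $\Omega(1/Q)$ the source $y$ is the only selected one within distance $r$ of $u$. So w.h.p.\ all required distances are found.

\paragraph{Lanes.} Say that two centers conflict if some point is within distance $R\Delta$ from both. Each center conflicts with at most $N^2$ others. Run $O(N^2\ell)$ rounds. In each, every center becomes active with probability $1/(2N^2)$, and an active center with no active conflicting center looks for its lane. Lanes found in the same round are disjoint. W.h.p.\ every center gets a turn, so the family is maximal.

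\subsection{Work and Span}

\begin{theorem}
The hopset of Theorem~\ref{thm:main} can be constructed w.h.p.\ with span $n^{1/2+o(1)}$ and work within the time bound of that theorem.
\end{theorem}
\begin{proof}
All cells of a family, and all calls to \textsc{Refine} in a phase, are processed in parallel. For a batch of searches we take the disjoint union of the cells involved, which has $n^{1+o(1)}$ vertices and polynomially bounded weights. The work is $\tilde O(Q)$ times its size, as in the sequential analysis, and the span is $n^{1/2+o(1)}$. There are polylogarithmically many batches in sequence.

Cells are formed by sorting. The rest of \textsc{Align} consists of $K^{O(1)}$ rounds of computations on $K^{O(1)}$ points at a time, and it increases the work by at most a factor $K^{O(1)}$. Since $K^{O(1)}=2^{O(\ell^{0.9})}$, both bounds follow.
\end{proof}

\end{document}
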